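\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[unicode]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\ord}{\operatorname{ord}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}
\newcommand{\bb}{\boldsymbol b}
\newcommand{\bc}{\boldsymbol c}
\newcommand{\bi}{\boldsymbol i}
\newcommand{\bj}{\boldsymbol j}
\newcommand{\bk}{\boldsymbol k}
\newcommand{\bu}{\boldsymbol u}

\begin{document}

\title[Generating series for Catalan's constant and its relatives]{Algebraic independence of generating series\\ for Catalan's constant and its relatives}
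\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the generating series $\beta(2)z+\beta(4)z^3+\dotsb$ of the even values of Dirichlet's beta function satisfies no algebraic differential equation whose coefficients are formal power series over~$\Q$.
More generally, the generating series of the non-critical values of all Dirichlet $L$-functions, and all their derivatives, take algebraically independent values over $\Q((z))$ at non-zero formal arguments that are defined over a number field and distinct up to sign.
A companion result is proved for multiple zeta values.
\end{abstract}

\maketitle

\section{Introduction}
\label{s1}

This paper is about polynomial relations between the even values of Dirichlet's beta function
$$
\beta(s)=L(s,\chi_{-4})=\sum_{k=0}^\infty\frac{(-1)^k}{(2k+1)^s},
$$
the first of which is Catalan's constant $\beta(2)$, and between their relatives.
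For a primitive Dirichlet character $\chi$, possibly trivial, the value $L(k,\chi)$ at an integer $k\ge2$ is \emph{non-critical} if $\chi(-1)=(-1)^{k-1}$; even beta values and odd zeta values are examples.
The remaining values are algebraic multiples of $\pi^k$. They are tied together by recursions like Euler's
\begin{equation}
\sum_{i=1}^{k-1}\zeta(2i)\zeta(2k-2i)=\bigl(k+\tfrac12\bigr)\zeta(2k)\qquad(k\ge2),
\label{euler}
\end{equation}
which expresses the differential equation of the cotangent.
The non-critical values are conjectured to be algebraically independent.
(A statement of this strength appears as an external input in the preprints \cite{Joint,Li26}. We have not been able to examine a proof of it, and we do not use it.)

The established results concern linear relations.
Following the work of K.~Ball and T.~Rivoal \cite{BR01} on odd zeta values, Rivoal and W.~Zudilin \cite{RZ03} showed that the even beta values span an infinite-dimensional space over~$\Q$, and Zudilin \cite{Zu19} located an irrational number among $\beta(2),\beta(4),\dots,\beta(12)$.
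The irrationality of $L(2,\chi_{-3})$ is proved in \cite{CDT24}, and that of $\beta(2)$ in the recent preprint \cite{OA26}; see \cite{La26} for other new results about individual values.
S.~Fischler \cite{Fi26} obtained a lower bound of order $\sqrt{s/\log s}$ for the dimension spanned by the odd zeta values up to $\zeta(s)$. See \cite{Mi25} for Dirichlet characters and \cite{FLSZ26} for the count of irrational values.

Here we treat relations of any degree, at the level of the generating series
$$
B_\chi(t)=\sum_{\substack{k\ge2\\ \chi(-1)=(-1)^{k-1}}}L(k,\chi)\,t^{k-1}.
$$
Thus $B_{\chi_{-4}}(t)=\beta(2)t+\beta(4)t^3+\dotsb$ and $B_1(t)=\zeta(3)t^2+\zeta(5)t^4+\dotsb$.
We prove unconditionally what the conjecture predicts for these series.
The result has the shape of the Lindemann--Weierstrass theorem, with the field $\Q((z))$ of formal Laurent series in place of~$\Q$.

\begin{theorem}
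\label{th1}
Let $K\subset\CC$ be a number field, and let $x_1,\dots,x_m\in zK[[z]]$ be non-zero series with $x_i\ne\pm x_j$ for $i\ne j$. Then the series
\begin{equation}
B_\chi^{(l)}\bigl(x_i(z)\bigr),\qquad \chi\ \text{primitive},\quad l\ge0,\quad 1\le i\le m,
\label{family}
\end{equation}
are algebraically independent over $\Q((z))$.
\end{theorem}

The coefficients of a relation may diverge and may have arbitrary denominators.
This makes the theorem arithmetic: its simplest case, $B_{\chi_{-4}}(z)\notin\Q[[z]]$, already says that some even beta value is irrational.
In this respect it differs from H\"older's theorem \cite{Ho87} on the gamma function and from its extensions \cite{BK76,DP25,HS08}, in which the coefficients are functions restricted by growth or by periodicity.

Let $\cF$ be the field of those elements of $\CC((z))$ that satisfy an algebraic differential equation over $\Q((z))$.
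It contains $\CC$, $K((z))$ and the generating series of the critical values.
We obtain the following arithmetic form of H\"older's theorem.

\begin{corollary}
\label{cor1}
The series \eqref{family} are algebraically independent over~$\cF$. So are the series $\Gamma(1+x_1(z)),\dots,\Gamma(1+x_m(z))$ and all their derivatives.
\end{corollary}

The method also reaches numbers that the conjecture above does not cover.
For integers $s_1,\dots,s_k\ge2$ and roots of unity $\varepsilon_1,\dots,\varepsilon_k$, form the word $w=(s_1,\varepsilon_1)\dotsb(s_k,\varepsilon_k)$ and set
$$
\zeta(w;t)=\sum_{m_1>\dots>m_k\ge1}\frac{\varepsilon_1^{m_1}\dotsb\varepsilon_k^{m_k}}{(m_1+t)^{s_1}\dotsb(m_k+t)^{s_k}},
$$
with $\zeta(w;t)=1$ for the empty word. The Taylor coefficients at $t=0$ are combinations of cyclotomic multiple zeta values.

\begin{theorem}
\label{th2}
The series $\zeta(w;z)$ are linearly independent over $\Q((z))$.
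Equivalently, every polynomial relation between them over $\Q((z))$ follows from the rule for multiplying nested sums.
\end{theorem}

Theorem~\ref{th1} comes from an estimate that involves only finitely many $L$-values and does not depend on heights. We write $\ord$ for the exponent of the largest power of $z$ dividing a series.

\begin{theorem}
\label{th3}
Let $\theta_1,\dots,\theta_\rho$ be members of the family \eqref{family} with distinct triples $(\chi,l,i)$. There is a constant $C$ with the following property. If
$$
\Phi(z,y)=\sum_{\nu=1}^Dc_\nu(z)\Phi_\nu(y)\ne0,
$$
where $c_\nu\in\Q[[z]]$ and the polynomials $\Phi_\nu\in\CC[y_1,\dots,y_\rho]$ have degree at most $\delta\ge1$, then
$$
\ord\Phi(z,\theta_1,\dots,\theta_\rho)\le\ord\Phi(z,y)+(2D\delta)^{CD}.
$$
\end{theorem}

\begin{corollary}
\label{cor2}
Let $\sum_ka_kz^k$ be a polynomial of positive degree in the series \eqref{family}, with coefficients in $\CC[z]$. Then, for some $c>0$ and all large $s$,
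$$
\dim_\Q(\Q a_0+\Q a_1+\dots+\Q a_s)\ge\frac{c\log s}{\log\log s}.
$$
\end{corollary}

For example, if $p$ and $q$ are polynomials, with $p$ symmetric and non-zero, then the numbers
$$
\sum_{i=1}^{k-1}p(i,k-i)\,\beta(2i)\beta(2k-2i)-q(k)\,\beta(2k),\qquad k=1,2,\dots,
$$
span an infinite-dimensional space over~$\Q$. So \eqref{euler} has no analogue for even beta values, even up to arbitrary rational corrections.

Our theorems do not decide the irrationality or transcendence of any individual value, and for the $L$-values themselves they do not improve the known dimension bounds.

Section~\ref{s2} contains the arithmetic lemma and describes the strategy in the simplest case. The complete proofs are given in Section~\ref{s3}.

\section{Outline of the construction}
\label{s2}

Expanding geometric series, we see that $B_\chi$ is the meromorphic function
\begin{equation}
B_\chi(t)=\frac12\sum_{m\ne0}\sgn(m)\chi(m)\biggl(\frac1{m-t}-\frac1m\biggr).
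\label{partial}
\end{equation}
If $a$ is a multiple of the conductor, a shift of the summation index in the symmetric partial sums gives
\begin{equation}
B_\chi(t-a)-B_\chi(t)=\frac12\sum_{|m|\le|a|}\bigl(\sgn(m-a)-\sgn m\bigr)\frac{\chi(m)}{m-t},
\label{shift}
\end{equation}
where $\sgn0=0$.

Let $d_n$ be the least common multiple of $1,\dots,n$, with $d_0=1$; by Chebyshev's bound, $d_n\le e^{2n}$.
We remove the poles in \eqref{shift} with the polynomial
$$
\omega_N(t)=\frac{d_{2N}}{(2N)!}\prod_{m=-N}^N(t-m),\qquad N\ge1.
$$
A polynomial over a number field will be called \emph{integer-valued} if its values at integer points are algebraic integers.

\begin{lemma}
\label{lem1}
\textup{(a)} The polynomials $\omega_N(t)$ and $\omega_N(t)/(t-m)$, for integers $|m|\le N$, are integer-valued and bounded by $e^{9N}$ in the disc $|t|\le N+\frac12$.

\textup{(b)} Let $Q$ be an integer-valued polynomial of degree at most $M$ in $r$ variables. Its Taylor coefficients of order less than $s$ at any point of $\Z^r$ become algebraic integers after multiplication by
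$$
\biggl(\prod_{i=1}^sd_{\lfloor M/i\rfloor}\biggr)^r\le e^{2rM(1+\log s)}.
$$
\end{lemma}

\begin{proof}
We have
$$
\frac{\omega_N(t)}{t-m}=d_{2N}\binom{2N}{N+m}^{-1}\binom{t+N}{N+m}\binom{t-m-1}{N-m},
$$
and $\binom{2N}{N+m}$ divides $d_{2N}$. In the disc, all the polynomials in (a) are bounded by $d_{2N}(2N+1)^{2N+1}/(2N)!\le e^{9N}$.

For (b), Newton's formula writes $Q(\bj+\boldsymbol\tau)$, for $\bj\in\Z^r$, as a combination of products $\binom{\tau_1}{m_1}\dotsb\binom{\tau_r}{m_r}$ with all $m_k\le M$ and with algebraic integer coefficients. For $m\ge1$, the coefficient of $\tau^k$ in
$$
\binom\tau m=\frac\tau m\prod_{i=1}^{m-1}\Bigl(\frac\tau i-1\Bigr)
$$
is a signed sum of reciprocals of products of $k$ distinct integers from $[1,m]$.
If $k<s$, a prime power $p^\nu$ divides at most $\min\{s,\lfloor M/p^\nu\rfloor\}$ of these integers. This minimum is the number of $i\le s$ with $p^\nu\le M/i$. Hence each product divides $\prod_{i\le s}d_{\lfloor M/i\rfloor}$.
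\end{proof}

We now sketch why $B=B_{\chi_{-4}}$ cannot be algebraic over $\Q((z))$.
Let $R_a(t)$ be the rational function \eqref{shift}. The substitution $t=a+z$ gives
\begin{equation}
R_a(a+z)=B(z)-B(a+z).
\label{split}
\end{equation}
The left-hand side has rational coefficients. On the right, the first term is independent of $a$, and the second is the local expansion of a single meromorphic function.
Take series $v_1,\dots,v_h\in\Q[[z]]$ and an auxiliary polynomial
$$
P(t,y,z)=\sum_{i=1}^h\sum_{k=0}^EP_{i,k}(t)\,y^kv_i(z),\qquad\deg P_{i,k}<En,
$$
where $E$ is large and $n\to\infty$.
By \eqref{split}, the rational series $P(a+z,R_a(a+z),z)$ is a combination of the $h(E+1)$ fixed series $v_iB^k$. The coefficients are the expansions at $t=a$ of meromorphic functions that do not depend on~$a$.

If $B$ satisfies an algebraic equation, we take for the $v_i$ suitable monomials in its coefficients. Then the series $v_iB^k$ span a space of dimension only $O(h)$, so only $O(h)$ functions have to be made small.
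After multiplication by $\omega_N^E$, with $N$ proportional to $n$, the box principle brings them down to $\exp(-cE^{3/2}n)$ on a disc of radius comparable with~$n$, using a polynomial $P$ of height $e^{En}$.
By Lemma~\ref{lem1}, the first $s$ coefficients of our rational series have denominators $\exp(O(En\log s))$. They therefore vanish at every $a=0,4,\dots,4n$, for $s$ as large as any fixed power of~$E$. A zero estimate shows that this is impossible.

\begin{remark}
Without the factor $\omega_N$, the denominators in \eqref{split} grow like $d_a^s$, which is far too large.
This factor does the job of the zeros at half-integers in \cite{Zu19}.
Denominators with logarithmic dependence on $s$, together with a non-explicit construction, are also central to \cite{Fi26}.
Making an auxiliary function small, instead of prescribing its zeros, is a device of M.~Waldschmidt \cite{Wa81}.
\end{remark}

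\section{General setting}
\label{s3}

Let $K\subset\CC$ be a number field. Let $\cH=K[y_1,\dots,y_\rho]$, with $\rho\ge1$, be a graded Hopf algebra in which each $y_i$ is homogeneous of positive weight.
Concretely, the affine space with coordinates $y=(y_1,\dots,y_\rho)$ is a group $G$ with identity at the origin, and if $Q$ is homogeneous of weight $k$, then so are the polynomials $Q(yy')$ and $Q(y^{-1})$.
For Theorems~\ref{th1} and~\ref{th3}, the group law is addition and all the weights are~$1$.

The weight of a polynomial is the largest weight of its monomials. Observe that $Q(y'y)-Q(y)$ and $Q(yy')-Q(y)$ have smaller weight in $y$ than~$Q$.
Let $\cH_E$ be the space of polynomials of weight at most $E$, and let $m_E=\dim\cH_E$.

Let $f=(f_1,\dots,f_\rho)$ be a $G$-valued meromorphic function of $\bu\in\CC^r$, holomorphic at the origin. For $\bj\in\Z_{\ge0}^r$ put
$$
R_{\bj}(\bu)=f(\bu)^{-1}f(\bu-\bj),
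$$
with coordinates $R_{\bj,i}$. We make two assumptions.

\smallskip
\textbf{(A)} There are non-zero vectors $\bb_1,\dots,\bb_p\in\Z^r$, not necessarily distinct, and a constant $C$ such that the following holds for every $n\ge1$. Put
$$
N=n\max_\nu\|\bb_\nu\|_1\qquad\text{and}\qquad\Omega(\bu)=2\prod_{\nu=1}^p\omega_N(\bb_\nu\cdot\bu).
$$
On the polydisc $|u_1|,\dots,|u_r|\le n$, the functions $\Omega f_i$ are holomorphic and bounded by $e^{Cn}$.
For $\bj\in\{0,\dots,n\}^r$, the functions $\Omega R_{\bj,i}$ are integer-valued polynomials over $K$ of degree at most $Cn$, and they and their conjugates are bounded by $e^{Cn}$ on this polydisc.

\smallskip
\textbf{(B)} If $\ell\in\cH$ is non-zero and additive, that is, $\ell(yy')=\ell(y)+\ell(y')$, and if $F\in K(\bu)$, then $F(\bu)+\ell(f(\bu))$ is not $\Z^r$-periodic.

\smallskip
Fix $\phi=(\phi_1,\dots,\phi_r)$, where the $\phi_k\in zK[[z]]$ are linearly independent over~$\Q$, and put $\theta=f(\phi(z))\in\CC[[z]]^\rho$.
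The non-zero elements of a finite-dimensional space of series have only finitely many orders, so there is an integer $\kappa$ with
\begin{equation}
\ord(\bb\cdot\phi)\le\kappa\qquad\text{for all non-zero }\bb\in\Z^r.
\label{kappa}
\end{equation}
Below, $C,C_1,C_2,\dots$ denote positive constants depending only on $K$, $G$, $f$ and~$\phi$.

\begin{proposition}
\label{prop}
Assume \textup{(A)} and \textup{(B)}. If $\Phi=\sum_{\nu=1}^Dc_\nu(z)\Phi_\nu(y)\ne0$, with $c_\nu\in\Q[[z]]$ and $\Phi_\nu\in\CC\otimes_K\cH_\delta$ for an integer $\delta\ge1$, then
$$
\ord\Phi(z,\theta)\le\ord\Phi(z,y)+(2D\delta)^{CD}.
$$
\end{proposition}

We begin with the choice of the series $v_1,\dots,v_h$.
Some care is needed, because polynomials in the $c_\nu$ may vanish to uncontrolled order.

\begin{lemma}
\label{lem2}
Let $\Phi$ be as in Proposition~\textup{\ref{prop}}, with $\Phi(0,y)\ne0$. Let $E>\delta$ and $s_0\ge1$ be integers. Suppose that
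$$
I=\lceil2D\log_2(E+1)\rceil\le E\qquad\text{and}\qquad\ord\Phi(z,\theta)\ge2^Is_0.
$$
Then there are an even integer $s$ with $2s_0\le s\le2^Is_0$ and series $v_1,\dots,v_h\in\Q[[z]]$, where $1\le h\le2^I$, such that:

\textup{(a)} $v_1,\dots,v_h$ are linearly independent modulo $z^{s/2}$;

\textup{(b)} the series $v_aQ(\theta)$, with $Q\in\cH_E$, span a subspace of $\CC[z]/(z^s)$ of dimension at most $C_1\delta hm_E/E$.
\end{lemma}

\begin{proof}
Let $U(e,s)$ be the subspace of $\CC[z]/(z^s)$ spanned by the monomials of degree at most $e$ in $c_1,\dots,c_D$.
Its dimension $h(e,s)$ is non-decreasing in both arguments. We have $h(0,s_0)=1$ and
$$
h(IE,2^Is_0)\le(E^2+1)^D\le2^I.
$$
Hence $h((i+1)E,2^{i+1}s_0)\le2h(iE,2^is_0)$ for some $i$ with $0\le i<I$.
Put $s=2^{i+1}s_0$ and $h=h(iE,s/2)$. Let $v_1,\dots,v_h$ be monomials of degree at most $iE$ that form a basis of $U(iE,s/2)$. This gives~(a).

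The numbers $h(e,s)$ with $iE\le e\le(i+1)E$ lie between $h$ and $2h$. Therefore $h(e+1,s)-h(e,s)\le h/E$ for some $e$ with $iE\le e<(i+1)E$.
Since $\Phi(0,y)\ne0$, multiplication by $\Phi$ is an injective map
$$
U(e,s)\otimes_K\cH_{E-\delta}\longrightarrow U(e+1,s)\otimes_K\cH_E.
$$
Its image is killed by the substitution $y=\theta$. The dimension in (b) is thus at most
$$
h(e+1,s)\,m_E-h(e,s)\,m_{E-\delta}\le\frac{hm_E}E+2h(m_E-m_{E-\delta}).
$$
It remains to use $m_E-m_{E-\delta}\le\delta(E+1)^{\rho-1}$ and $m_E\ge E^\rho/C$.
\end{proof}

Our auxiliary polynomials have the form
\begin{equation}
P(\bu,y,z)=\sum_{a=1}^h\;\sum_{y^\alpha\in\cH_E}P_{a,\alpha}(\bu)\,y^\alpha v_a(z),
\qquad\deg P_{a,\alpha}\le rEn,
\label{aux}
\end{equation}
where the $P_{a,\alpha}\in\Q[\bu]$ are not all zero. For $\bj\in\Z_{\ge0}^r$ we set
$$
P_{[\bj]}=P\bigl(\bj+\phi(z),\,R_{\bj}(\bj+\phi(z)),\,z\bigr)\in K((z)).
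$$
By \eqref{kappa}, the substitution $\bu=\bj+\phi(z)$ is defined on every rational function whose denominator is a product of factors $\bb\cdot\bu-m$, with $\bb\in\Z^r\setminus\{0\}$ and $m\in\Z$.
By (A), the $R_{\bj,i}$ are of this kind. We use the same notation when the coefficients $P_{a,\alpha}$ are rational functions of this kind.

\begin{lemma}
\label{lem3}
Fix $E\ge1$, $s\ge2$ and $v_1,\dots,v_h\in\Q[[z]]$. Let $g$ be the dimension of the subspace of $\CC[z]/(z^s)$ spanned by the series $v_aQ(\theta)$, with $Q\in\cH_E$. If
\begin{equation}
C_2\,g\,(\log s)^{r+1}\le hm_E,
\label{room}
\end{equation}
then for every large $n$ there is a polynomial \eqref{aux} such that
$$
\ord P_{[\bj]}\ge s-p\kappa E\qquad\text{for all }\bj\in\{0,\dots,(r+1)n\}^r.
$$
\end{lemma}

\begin{proof}
Throughout, $n$ is so large that quantities independent of $n$, and fixed powers of $n$, are at most $e^n$.
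Let $\cD$ be the polydisc of radius $n'=6(r+1)n$, and let $\Omega$ be the polynomial that (A) attaches to~$n'$. We look for
$$
P_{a,\alpha}(\bu)=\sum_{0\le k_1,\dots,k_r<En}\xi_{a,\alpha,\bk}\binom{u_1}{k_1}\dotsb\binom{u_r}{k_r},
\qquad\xi_{a,\alpha,\bk}\in\Z,\quad|\xi_{a,\alpha,\bk}|\le e^{En}.
$$
On $\cD$, each binomial factor is at most $2^{n'+En}$ in absolute value.

Choose a basis $w_1,\dots,w_g$ of the subspace in the statement.
The value of a monomial $y^\alpha\in\cH_E$ at $f(\bu)^{-1}\theta$ is a polynomial of weight at most $E$ in $f(\bu)$ and~$\theta$. Consequently,
\begin{equation}
\Omega(\bu)^EP\bigl(\bu,f(\bu)^{-1}\theta,z\bigr)\equiv\sum_{\gamma=1}^gF_\gamma(\bu)\,w_\gamma(z)\pmod{z^s}.
\label{expand}
\end{equation}
The functions $F_\gamma$ are linear in the unknowns $\xi$. By (A) and Lemma~\ref{lem1}(a), they are holomorphic and bounded by $e^{C_3En}$ on~$\cD$.
Write $F_\gamma(\bu)=\sum_{\bk}F_{\gamma,\bk}\,(\bu/n')^{\bk}$, so that $|F_{\gamma,\bk}|\le e^{C_3En}$.

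Let $\lambda\ge C_3$ be an integer, to be fixed below, and put $T=\lambda En$.
There are more than $\exp\bigl(hm_E(En)^{r+1}\bigr)$ integer vectors $\xi$ with entries in $[0,e^{En}]$.
The disc of radius $e^T$ is covered by at most $e^{5T}$ sets of diameter $e^{-T}$.
Apply the box principle to the $gT^r$ numbers $F_{\gamma,\bk}$ with $k_1,\dots,k_r<T$. Provided that
\begin{equation}
5g\lambda^{r+1}\le hm_E,
\label{box}
\end{equation}
we obtain a non-zero vector $\xi$ for which all these numbers have absolute value at most $e^{-T}$. On the polydisc $\frac13\cD$ we then have
$$
|F_\gamma(\bu)|\le\bigl(\tfrac32\bigr)^r\bigl(e^{-T}+re^{C_3En}3^{-T}\bigr)\le e^{(C_3-\lambda)En}.
$$

Now take $\bj\in\{0,\dots,(r+1)n\}^r$ and put $A_{\bj}=\Omega(\bj+\phi)^EP_{[\bj]}$.
Near $\bu=\bj$ the function $f(\bu-\bj)$ is holomorphic, and the substitution $\bu=\bj+\phi$ turns it into~$\theta$. Hence \eqref{expand} gives
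$$
A_{\bj}\equiv\sum_{\gamma=1}^gF_\gamma(\bj+\phi(z))\,w_\gamma(z)\pmod{z^s}.
$$
The unit polydisc around $\bj$ lies in $\frac13\cD$. By Cauchy's inequalities, the first $s$ coefficients of $A_{\bj}$ are at most $e^{(C_3+1-\lambda)En}$ in absolute value.

On the other hand, $A_{\bj}=\sum_aQ_a(\bj+\phi)\,v_a$, where
$$
Q_a(\bu)=\Omega(\bu)^E\sum_\alpha P_{a,\alpha}(\bu)\,R_{\bj}(\bu)^\alpha.
$$
By (A), this is an integer-valued polynomial over $K$ of degree at most $CEn$, and its conjugates are bounded by $e^{CEn}$ on~$\cD$.
Lemma~\ref{lem1}(b) and Cauchy's inequalities show that the first $s$ coefficients of $A_{\bj}$ have denominators and conjugates bounded by $e^{C_4En\log s}$.
Taking the norm, we see that each of them is either zero or at least $e^{-2[K:\Q]C_4En\log s}$ in absolute value.

Choose $\lambda=\lceil C_3+2+2[K:\Q]C_4\log s\rceil$. Then \eqref{box} follows from \eqref{room} for a suitable $C_2$, and the two bounds force $\ord A_{\bj}\ge s$.
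Finally, $\ord\Omega(\bj+\phi)\le p\kappa$ by \eqref{kappa}, because the zeros of $\omega_N$ are simple.
\end{proof}

We split the zero estimate into two lemmas. The first concerns polynomials in $\bu$ alone.
It combines a stabilizer argument in the style of \cite{MW81} with the following theorem of L.~Ein and R.~Lazarsfeld \cite[Introduction, Theorem, parts (i) and (ii)]{EL99}, applied to $\mathcal O(M)$ on $\mathbb P^r$ and restricted to~$\CC^r$.

\smallskip
\emph{Let $\mathcal I\subset\CC[u_1,\dots,u_r]$ be an ideal generated by non-zero polynomials of degree at most $M$. There are irreducible subvarieties $Z_\nu$ of its zero set, including all the irreducible components, and positive integers $a_\nu$ such that
\begin{equation}
\sum_\nu a_\nu\,M^{\dim Z_\nu}\deg Z_\nu\le M^r,
\label{bezout}
\end{equation}
with the following property. A polynomial lies in the localization of $\mathcal I$ at a point if it vanishes to order at least $ra_\nu$ along each $Z_\nu$ through that point.}

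\begin{lemma}
\label{lem4}
Let $A\ge2$ and $n\ge A^r$ be integers. Let $\Delta\in\CC[\bu]$ be non-zero and of degree at most $An$. If $\ord\Delta(\bj+\phi)\ge\sigma$ for all $\bj\in\{0,\dots,rn\}^r$, then $\sigma\le r\kappa A^r$.
\end{lemma}

\begin{proof}
Call an irreducible variety \emph{flat} if it lies in a hyperplane $\bb\cdot\bu=c$, with $\bb\in\Z^r\setminus\{0\}$ and $c\in\CC$.
Let $\mathcal I_k$ be the ideal generated by the polynomials $\Delta(\bu+\bi)$ with $\bi\in\{0,\dots,kn\}^r$, and let $V_k$ be its zero set.
We claim that, for $0\le k\le r-1$, every non-flat irreducible subvariety of $V_k$ has dimension at most $r-1-k$.

This is clear for $k=0$. Assume it for some $k\le r-2$, and suppose that $X\subset V_{k+1}$ is non-flat of dimension $r-1-k$.
The translates $X+\bi$ with $\bi\in\{0,\dots,n\}^r$ lie in $V_k$. They are components of $V_k$, because an irreducible variety containing a non-flat one is non-flat.
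By \eqref{bezout}, at most $(An)^{k+1}$ of them are distinct.

Let $\Lambda\subset\Z^r$ be the stabilizer of~$X$. Then $X$ contains a translate of $\CC\Lambda$, the Zariski closure of~$\Lambda$. It cannot equal this translate, which would make it flat.
So $\Lambda$ has rank at most $r-2-k$, and some $k+2$ coordinate vectors are linearly independent modulo $\Q\Lambda$.
This produces $(n+1)^{k+2}>(An)^{k+1}$ distinct translates, a contradiction. The claim follows.

Points are flat, so all irreducible subvarieties of $V_{r-1}$ are flat.
Apply the theorem above to $\mathcal I_{r-1}$, with $M=An$, and choose non-zero $\bc_\nu\in\Z^r$ such that $\bc_\nu\cdot\bu$ is constant on~$Z_\nu$.
For $\bj\in\{0,\dots,n\}^r$, the product
$$
\prod_{\nu:\,\bj\in Z_\nu}\bigl(\bc_\nu\cdot(\bu-\bj)\bigr)^{ra_\nu}
$$
lies in the localization of $\mathcal I_{r-1}$ at~$\bj$.
Every generator of this ideal has order at least $\sigma$ at $\bu=\bj+\phi$. By \eqref{kappa},
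$$
\sigma\le r\kappa\sum_{\nu:\,\bj\in Z_\nu}a_\nu.
$$
The variety $Z_\nu$ contains at most $(n+1)^{\dim Z_\nu}\deg Z_\nu$ of these points $\bj$; this follows by induction on the dimension, on slicing by the level sets of a non-constant coordinate.
Summing over $\bj$ and using \eqref{bezout} with $n+1\le An$, we get $\sigma(n+1)^r\le r\kappa(An)^r$.
\end{proof}

The second lemma is a difference analogue of Shidlovskii's lemma \cite{Sh89}. The determination of invariants in its proof is a standard argument of difference Galois theory; compare \cite{HS08}.

\begin{lemma}
\label{lem5}
Let $v_1,\dots,v_h\in\Q[[z]]$ be linearly independent modulo $z^{s/2}$, and put $\mu=hm_E$. If $n$ is large, then for every polynomial \eqref{aux} there is $\bj\in\{0,\dots,(r+1)n\}^r$ with
$$
\ord P_{[\bj]}\le\frac s2+r\kappa(2rE\mu)^r.
$$
\end{lemma}

\begin{proof}
For $\bi\in\Z_{\ge0}^r$ and $Q\in K(\bu)[y]$, define
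$$
(S^{\bi}Q)(\bu,y)=Q\bigl(\bu+\bi,\;f(\bu+\bi)^{-1}f(\bu)\,y\bigr).
$$
This lies in $K(\bu)[y]$, since $f(\bu+\bi)^{-1}f(\bu)=R_{\bi}(\bu+\bi)$. We have $S^{\bi}S^{\bi'}=S^{\bi+\bi'}$.

We first show that the only polynomials invariant under all $S^{\bi}$ are the elements of~$K$.
Otherwise, take an invariant $Q\notin K$ of least weight. This weight is positive, because periodic rational functions are constant.
For $y'\in K^\rho$, the polynomial $Q(\bu,yy')-Q(\bu,y)$ is invariant and of smaller weight, so it equals a constant $\ell(y')\in K$.
Taking for $y$ the identity, we get $Q(\bu,y')=F(\bu)+\ell(y')$ with $F\in K(\bu)$.
It follows that $\ell$ is a non-zero additive polynomial over~$K$.
The invariance of $Q$ now says that $F(\bu)-\ell(f(\bu))$ is periodic, contrary to~(B).

Let $\mathcal M$ be the $\mu$-dimensional $K(\bu)$-space with formal basis $y^\alpha v_a$, where $y^\alpha\in\cH_E$.
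The operators $S^{\bi}$ act on $\mathcal M$ semilinearly, leaving the symbols $v_a$ fixed, and
\begin{equation}
(S^{\bi}P)_{[\bj]}=P_{[\bi+\bj]}.
\label{move}
\end{equation}
Let $\cW_k$ be the span of the $S^{\bi}P$ with $i_1+\dots+i_r\le k$.
We have $\cW_k=\cW_{k+1}$ for some $k<\mu$, and then $\cW=\cW_k$ is mapped into itself by all~$S^{\bi}$.

Order the basis of $\mathcal M$ by non-decreasing weight. Choose a non-zero $v\in\cW$ whose leading basis element is as small as possible, and scale its leading coefficient to~$1$.
Then $S^{\bi}v-v\in\cW$ involves only earlier basis elements, so it is zero.
By the first part of the proof, $v$ is a non-zero $K$-linear combination of $v_1,\dots,v_h$. In particular, $\ord v<s/2$.

Choose a basis $S^{\bi_1}P,\dots,S^{\bi_\tau}P$ of $\cW$, where $\tau\le\mu$ and the entries of each $\bi_\nu$ are less than~$\mu$.
There is a product $\Pi$ of factors $\bb\cdot\bu-m$, depending only on $E$ and $\mu$, such that all $\Pi S^{\bi_\nu}P$ have polynomial coordinates. For large $n$ their degrees are at most $2rEn$.
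Cramer's rule gives
$$
\Delta\,v=\sum_{\nu=1}^\tau\Delta_\nu\,\Pi\,S^{\bi_\nu}P,
$$
where $\Delta_\nu\in K[\bu]$ and $\Delta$ is a non-zero minor, of degree at most $2rE\mu n$.
Let $\sigma$ be the least value of $\ord P_{[\bj]}$ on $\{0,\dots,(r+1)n\}^r$.
If $n\ge\mu$, then \eqref{move} shows that $\ord\Delta(\bj+\phi)\ge\sigma-s/2$ for all $\bj\in\{0,\dots,rn\}^r$.
Lemma~\ref{lem4} with $A=2rE\mu$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\textup{\ref{prop}}]
If $\ord\Phi(z,y)=e$, then deleting the terms of degree less than $e$ from every $c_\nu$ does not change~$\Phi$. Dividing by $z^e$, we may assume that $\Phi(0,y)\ne0$.

Put $E=(2D\delta)^L$, where $L$ is a large integer constant to be chosen. With $I$ as in Lemma~\ref{lem2}, we have $2^I\le E^{5D}$ and $m_E\le E^{2\rho}$. Take
$$
s_0=p\kappa E+r\kappa\bigl(2rE^{5D+2\rho+1}\bigr)^r+1.
$$
Then $2^Is_0\le E^{C_5D}$, with $C_5$ independent of~$L$. Since $2D\delta\ge2$, we can fix $L$, independently of $D$ and $\delta$, so that
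$$
E>\delta,\qquad I\le E,\qquad C_1C_2\,\delta\,(C_5D\log E)^{r+1}\le E.
$$

Suppose that $\ord\Phi(z,\theta)\ge2^Is_0$, and take $s$ and $v_1,\dots,v_h$ from Lemma~\ref{lem2}. Condition \eqref{room} holds by the choice of~$L$.
For large $n$, Lemmas~\ref{lem3} and~\ref{lem5} give
$$
s-p\kappa E\le\frac s2+r\kappa(2rEhm_E)^r.
$$
This implies $s/2<s_0$, a contradiction. Hence $\ord\Phi(z,\theta)<(2D\delta)^{C_5LD}$.
\end{proof}

\begin{proof}[Proof of Theorems~\textup{\ref{th1}} and~\textup{\ref{th3}}]
Theorem~\ref{th1} follows from Theorem~\ref{th3} on clearing denominators in a relation.

To prove Theorem~\ref{th3}, enlarge $K$ so that it contains the values of the characters involved, and let $q$ be a common multiple of their conductors.
Choose a basis $\phi_1,\dots,\phi_r$ of the $\Q$-span of $x_1,\dots,x_m$, scaled so that these series have coordinates in $q\Z^r$. Then $\theta_i=f_i(\phi)$, where
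$$
f_i(\bu)=B_{\chi_i}^{(l_i)}(\bb_i\cdot\bu),\qquad\bb_i\in q\Z^r\setminus\{0\},
$$
and the triples $(\chi_i,l_i,\pm\bb_i)$ are distinct. We apply Proposition~\ref{prop} to the additive group, with all weights equal to~$1$.

In (A), take each $\bb_i$ with multiplicity $l_i+1$.
By \eqref{partial}, the poles of $B_\chi^{(l)}$ are at integers and have order at most $l+1$, and $B_\chi^{(l)}(t)=O(N)$ on the circle $|t|=N+\frac12$.
Lemma~\ref{lem1}(a) and the maximum principle give the assertion about $\Omega f_i$.
By \eqref{shift}, the function $2R_{\bj,i}$ is a combination of the fractions $(m-\bb_i\cdot\bu)^{-l_i-1}$, $|m|\le N$, whose coefficients are algebraic integers with bounded conjugates.
So the assertion about $\Omega R_{\bj,i}$ also follows from Lemma~\ref{lem1}(a).

To check (B), suppose that $F+\sum_i\lambda_if_i$ is periodic, with $F\in K(\bu)$ and the $\lambda_i\in K$ not all zero.
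Choose $\bc\in\Z^r$ at which the denominator of $F$ does not vanish, such that the numbers $b_i=|\bb_i\cdot\bc|$ are non-zero and $b_i=b_j$ only if $\bb_i=\pm\bb_j$.
Each $B_\chi^{(l)}$ is even or odd. After changing the signs of some $\lambda_i$, we find that
$$
F(t\bc)+\sum_i\lambda_iB_{\chi_i}^{(l_i)}(b_it)
$$
has period~$1$, and the triples $(\chi_i,l_i,b_i)$ are distinct.

Extend the characters by zero to $\Q\setminus\Z$. At a rational point $t_0$ of large absolute value, the coefficient of $(t_0-t)^{-l-1}$ in this function is
$$
\frac{l!}2\,\sgn(t_0)\sum_{i:\,l_i=l}\lambda_ib_i^{-l-1}\chi_i(b_it_0).
$$
The sum depends only on $t_0$ modulo~$1$. Comparing large positive and negative $t_0$ in the same class, we see that it vanishes identically.
Take an index $i_0$ with $\lambda_{i_0}\ne0$ and $b=b_{i_0}$ maximal. Put $l=l_{i_0}$ and $t_0=a/b$, with $a$ coprime to~$b$.
The terms with $b_i<b$ drop out, and we are left with
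$$
\sum_{i:\,l_i=l,\;b_i=b}\lambda_i\chi_i(a)=0\qquad\text{for all $a$ coprime to $b$}.
$$
These $\chi_i$ are distinct primitive characters with conductors dividing $b$, so they induce distinct characters modulo~$b$. This contradicts the linear independence of characters.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{th2}}]
A relation involves only $q$-th roots of unity and words of weight $s_1+\dots+s_k\le W$, for some $q$ and $W\ge2$. Let $K=\Q(e^{2\pi i/q})$.
Consider the $K$-span of the words in the letters $(s,\varepsilon)$ with $s\ge2$ and $\varepsilon^q=1$.
By M.~Hoffman's results \cite[Sections 2 and 3]{Ho00}, the quasi-shuffle product (the rule for multiplying nested sums) and the deconcatenation coproduct make it a graded Hopf algebra, and as an algebra it is freely generated by the Lyndon words.

Let $\cH$ be the subalgebra generated by the Lyndon words of weight at most~$W$. It contains all words of weight at most $W$, so it is a Hopf subalgebra.
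The points of $G$ are the algebra homomorphisms on $\cH$, and $(yy')(w)=\sum_{w=w'w''}y(w')\,y'(w'')$.
Take $r=1$ and $\phi=z/q$, and let $f(u)$ be the homomorphism $w\mapsto\zeta(w;t)$, where $t=qu$.

In $\zeta(w;t-qj)$, shift the indices by $qj$ and separate the positive ones from the rest. This shows that $f(u-j)=f(u)R_j(u)$, where
$$
R_j(u)\colon\ w\longmapsto\sum_{0\ge m_1>\dots>m_k>-qj}\frac{\varepsilon_1^{m_1}\dotsb\varepsilon_k^{m_k}}{(m_1+t)^{s_1}\dotsb(m_k+t)^{s_k}}.
$$
For $w$ of weight at most $W$, the function $\zeta(w;t)$ has poles of order at most $W$ at the negative integers and no others, and it is bounded independently of $N$ on the circle $|t|=N+\frac12$.
By Lemma~\ref{lem1}(a), condition (A) holds with $\Omega=2\omega_N(qu)^W$.

The additive elements of $\cH$ are linear combinations of letters. Suppose that a rational function of $t$ plus
$$
\sum_{s,\varepsilon}\lambda_{s,\varepsilon}\sum_{m\ge1}\frac{\varepsilon^m}{(m+t)^s}
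$$
has period~$q$. It has no poles far to the right, and hence none at all. So $\sum_\varepsilon\lambda_{s,\varepsilon}\varepsilon^m=0$ for every $s$ and all large $m$, and all $\lambda_{s,\varepsilon}$ vanish. This is~(B).

A non-trivial $\Q[[z]]$-linear combination of our words is a non-zero polynomial $\Phi$ of the form considered in Proposition~\ref{prop}. Therefore $\Phi(z,\theta)\ne0$.
\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{cor1}}]
The field $K((z))$ is algebraic over $\Q((z))$. The successive derivatives of $B_\chi(x_i(z))$ and the series $B_\chi^{(l)}(x_i(z))$ are related by an invertible triangular matrix over $K((z))$.
So Theorem~\ref{th1} says that the series $B_\chi(x_i(z))$ are differentially independent over $K((z))$.
The extension $\cF$ of $K((z))$ is differentially algebraic, and differential transcendence degree is additive in towers \cite[Chapter~II]{Ko73}. Hence they are differentially independent over~$\cF$, which is the first assertion.

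With Euler's constant $\gamma$, we have
$$
B_1(t)=-\frac{\Gamma'(1+t)}{\Gamma(1+t)}-\gamma+\frac1{2t}-\frac\pi2\cot\pi t,
$$
and $\cot\pi x_i(z)\in\cF$. The differential field generated over $\cF$ by the $m$ series $\Gamma(1+x_i(z))$ therefore contains the $m$ series $B_1(x_i(z))$. It has differential transcendence degree $m$, which is the second assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{cor2}}]
Write the series as $\Psi(z,\theta)$, where $\Psi\in\CC[z,y]$ has degree $e$ in $z$ and degree $\delta\ge1$ in~$y$.
Let $\xi_1,\dots,\xi_M$ be a basis of $\Q a_0+\dots+\Q a_s$. Then
$$
\Psi(z,\theta)\equiv\sum_{\nu=1}^M\xi_\nu c_\nu(z)\pmod{z^{s+1}},\qquad c_\nu\in\Q[z].
$$
The polynomial $\Phi=\Psi-\sum_\nu\xi_\nu c_\nu$ is non-zero, and $\ord\Phi(z,y)\le e$.
Theorem~\ref{th3} with $D=M+e+1$ gives $s<e+(2D\delta)^{CD}$. Hence $M\ge c\log s/\log\log s$ for all large~$s$.
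\end{proof}

\end{document}
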